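\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\kar}{\operatorname{char}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\eps}{\varepsilon}

\title{Maximal tori and the growth of degree bounds for invariant rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

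\begin{abstract}
Let $V$ be a representation of a connected reductive group in characteristic zero. We show that the degree needed to define the null cone, and the degree needed to generate the invariant ring, are bounded by a polynomial in $\dim V$ and the null cone bound for a maximal torus.

It follows that both degrees are $2^{\Theta(n)}$ for cubic forms in $n$ variables and for $n\times n\times n$ tensors, for any number of copies. The previous upper bound was $2^{O(n^2)}$, and the exponential lower bounds of Derksen and Makam required three forms or five tensors. Our lower bound holds for a single form or tensor in every characteristic. The upper bound does not extend to all characteristics: in characteristic $2$, pairs of cubic forms in $3n$ variables require invariants of degree at least $2^{n^2}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivation}
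Throughout, $K$ is an algebraically closed field. This paper is about how fast the degrees of generating invariants grow with the size of the group. Here is a special case of what we prove.

\begin{theorem}\label{thm:sample}
Let $\kar(K)=0$. The least $D$ for which the $\SL_n$-invariants of a cubic form in $n$ variables are generated in degree at most $D$ is $2^{\Theta(n)}$.
\end{theorem}

Such questions are a starting point for the approach to orbit closure problems in Geometric Complexity Theory \cite{Mul17}. Derksen and Makam proved exponential lower bounds for tuples of cubic forms and of tensors, first in characteristic zero \cite{DM20} and then in positive characteristic \cite{DM21}. They transfer a lower bound from a torus to a larger group, and the resulting exponent is linear in the \emph{rank} of the group. The general upper bound of Derksen \cite{Der01} comes from the degree of an orbit closure, and its exponent is linear in the \emph{dimension} of the group. For $\SL_n$ this leaves the range between $2^{\Omega(n)}$ and $2^{O(n^2)}$. As far as we know, the following problem was open.

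\begin{problem}\label{prob:main}
Can a reductive group need invariants of much larger degree than its maximal torus does? In particular, do cubic forms and tensors need degree $2^{\Theta(n)}$, or more?
\end{problem}

The answer depends on the characteristic. In characteristic zero, the torus accounts for the degree up to a polynomial. In characteristic $2$, cubic forms need degree $2^{\Omega(n^2)}$ as soon as there are two of them.

The upper bound is the main difficulty. Invariants are sections of powers of an ample $\Q$-line bundle on the projective quotient, so we want an effective base point freeness theorem. The usual theorems apply to line bundles. The first power that is a line bundle is the least common multiple of many local indices, and this is far too large. We avoid it by using the metric that the quotient inherits from the Kempf--Ness set. Every unitary element of the group lies in a maximal torus, so the torus controls approximate symmetries of a vector as well as exact ones. This forces every subvariety of the quotient to have large volume, and the method of Angehrn and Siu then produces the invariants.

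\section{Introduction and main results}
We fix notation and recall the known bounds. Then we state the general upper bound, its application to forms and tensors, and the result in positive characteristic.

\subsection{Invariant theory}
Let $V$ be a rational representation of a reductive group $G$. A vector $v\in V$ is \emph{unstable} if $0\in\overline{Gv}$, and \emph{semistable} otherwise. The unstable vectors form the null cone, which is also the common zero set of the homogeneous invariants of positive degree. We write $\beta(G,V)$ for the least $D$ such that $K[V]^G$ is generated in degree $\le D$. We write $\sigma(G,V)$ for the least $D\geq 0$ such that the null cone is cut out by homogeneous invariants of positive degree $\le D$. Thus $\sigma(G,V)\le\beta(G,V)$. Both numbers for $V^{\oplus m}$ are non-decreasing in $m$, as one sees by restricting invariants.

The first general upper bounds are due to Popov \cite{Pop81}. Derksen \cite{Der01} improved them, and showed that in characteristic zero
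\begin{equation}\label{eq:derksen}
\beta(G,V)\le\max\left\{2,\ \tfrac38\dim(V)\,\sigma(G,V)^2\right\}.
\end{equation}
For forms of degree $d$ in $n$ variables his bound on $\sigma$ is $d^{O(n^2)}$, and for $n\times n\times n$ tensors it is $2^{O(n^2)}$.

\subsection{Degree upper bounds via maximal tori}
Our main result is the following.

\begin{theorem}\label{thm:main}
Let $\kar(K)=0$. Let $G$ be a connected reductive group with maximal torus $T$, and let $V$ be a rational representation of dimension $N\geq1$. Put $r=\max\{1,\sigma(T,V)\}$. Then
$$
\sigma(G,V)\le 10^7(N+2)^4\,r^4\log^2(16r).
$$
Consequently $\beta(G,V)\le C N^9r^8\log^4(16r)$ for an absolute constant $C$.
\end{theorem}

The number $r$ can be read off from the weights. If $G$ has rank $s$ and the weights, written in $\Z^s$, have Euclidean length at most $A\geq 1$, then $r\le(s+1)A^s$ (Lemma~\ref{lem:torus-bounds}). So the rank takes the place of the dimension of $G$ in the exponent. For $\SL_n\times\SL_n$ acting on tuples of matrices, Birkhoff's theorem gives $r=n$. In characteristic zero we thus recover, with a worse exponent, the polynomial bound for matrix semi-invariants of \cite{DM17}. Theorem~\ref{thm:main} can be compared with the fact that the gap of a representation is at least its weight margin \cite{BFG19}, which is a similar reduction to the torus for geodesic optimization.

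\subsection{Cubic forms and tensor actions}
Let $\SL_n$ act on the space $S^d(K^n)$ of forms of degree $d$, and let $\SL_n^3$ act on $K^n\otimes K^n\otimes K^n$. For $n$ divisible by $3$, Derksen and Makam \cite[Theorems~2.8 and~2.9]{DM21} proved
$$
\beta(\SL_n,S^3(K^n)^{\oplus3})\ge\tfrac23(4^{n/3}-1),\qquad
\beta(\SL_n^3,((K^n)^{\otimes3})^{\oplus5})\ge4^{n/3}-1,
$$
the first under the assumption $\kar(K)\ne2$. We need only one copy, and we raise the base from $4^{1/3}$ to $2$.

\begin{theorem}\label{thm:lower}
In every characteristic, and for all $n\ge8$,
$$
\sigma(\SL_n,S^3(K^n))\ge\frac{n2^n}{100}\qquad\text{and}\qquad
\sigma(\SL_n^3,(K^n)^{\otimes3})\ge\frac{n2^n}{100}.
$$
If $n\ge2$, $d\ge3$ and $d-1\ne0$ in $K$, then $\sigma(\SL_n,S^d(K^n))\ge\frac nd(d-1)^{n-1}$.
\end{theorem}

Together with Theorem~\ref{thm:main}, this determines the order of growth.

\begin{theorem}\label{thm:growth}
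Let $\kar(K)=0$. Uniformly in $m\ge1$,
$$
\beta(\SL_n,S^3(K^n)^{\oplus m})\le n^{O(1)}3^{8n},\qquad
\beta(\SL_n^3,((K^n)^{\otimes3})^{\oplus m})\le n^{O(1)}3^{12n}.
$$
Hence $\sigma$ and $\beta$ are $2^{\Theta(n)}$ for both actions. More generally, both are $d^{\Theta(n)}$ for the action of $\SL_n$ on $S^d(K^n)^{\oplus m}$, uniformly in $n,d\ge3$ and $m\geq 1$.
\end{theorem}

\subsection{Positive characteristic}
The hypothesis on the characteristic in Theorems~\ref{thm:main} and~\ref{thm:growth} cannot be dropped.

\begin{theorem}\label{thm:charp}
Let $\kar(K)=p>0$, and let $V$ be a vector space of dimension $3n$. Then
$$
\sigma(\SL(V),S^{p+1}(V)^{\oplus2})\ge 2n\,p^{n^2}.
$$
In particular, in characteristic $2$, pairs and triples of cubic forms in $3n$ variables require invariants of degree at least $2n\,2^{n^2}$.
\end{theorem}

For fixed $p$, the torus bound for this representation is $2^{O(n)}$. So the analogue of Theorem~\ref{thm:main} is false in every positive characteristic.

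We do not determine the best base of the exponential in Theorem~\ref{thm:growth}. We also prove no upper bounds in positive characteristic. There the order of growth for cubic forms and for tensors remains open.

\subsection{Organization}
Section~\ref{sec:torus} describes $\sigma(T,V)$ in terms of weights. In Section~\ref{sec:circle} we study approximate symmetries of vectors in the Kempf--Ness set. Section~\ref{sec:degrees} turns this into a lower bound for the degrees of subvarieties of the quotient, and Section~\ref{sec:upper} proves Theorem~\ref{thm:main}. Theorems~\ref{thm:lower} and~\ref{thm:growth} are proved in Section~\ref{sec:lower}, and Theorem~\ref{thm:charp} in Section~\ref{sec:charp}.

\section{Invariant theory for torus actions}\label{sec:torus}
The material in this section is standard, see \cite{Weh93}, and holds in any characteristic. Let $V$ be a representation of a torus $T$, with set of weights $\Omega$. Consider the rational polytope
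$$
\Pi=\Big\{a\in\R_{\ge0}^\Omega\ \Big|\ \sum_wa_w=1,\ \sum_wa_ww=0\Big\}.
$$
A vector is $T$-semistable if and only if some point of $\Pi$ is supported on the weights that occur in it. For a vertex $a$ of $\Pi$, let $q(a)$ be the least positive integer such that $q(a)a$ is integral.

\begin{lemma}\label{lem:vertices}
If $\Pi\ne\emptyset$, then $\sigma(T,V)$ is the maximum of $q(a)$ over the vertices $a$ of $\Pi$.
\end{lemma}

\begin{proof}
In a weight basis, the invariants are spanned by monomials. Let $v$ be semistable. The points of $\Pi$ supported on the weights of $v$ form a non-empty face. A vertex $a$ of this face gives an invariant monomial of degree $q(a)$ that is non-zero at $v$. Conversely, suppose the weights of $v$ are exactly the support of a vertex $a$. Then the face is $\{a\}$, so every invariant monomial that is non-zero at $v$ has degree divisible by $q(a)$.
\end{proof}

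\begin{lemma}\label{lem:torus-bounds}
We have the following bounds.
\begin{enumerate}
\item If $\Omega\subseteq\Z^s$ consists of vectors of length at most $A\ge1$, then $\sigma(T,V)\le(s+1)A^s$.
\item For a maximal torus of $\SL_n$ acting on $S^d(K^n)^{\oplus m}$, we have $\sigma\le nd^{n-1}$.
\item For a maximal torus of $\SL_n^3$ acting on $((K^n)^{\otimes3})^{\oplus m}$, we have $\sigma\le n3^{3n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The support of a vertex $a$ is affinely independent. In (1), it consists of $k+1$ vectors spanning a space of dimension $k\le s$. The linear relation among them is given by $k\times k$ minors, and each is at most $A^k$ in absolute value by Hadamard's inequality.

In (2), represent the weights by exponent vectors $w\in\Z^n$. Those in the support of $a$ are linearly independent, and $\sum_w\frac nda_ww=(1,\dots,1)$. By Cramer's rule, $\delta\frac nda$ is integral for some non-zero minor $\delta$, and $|\delta|\le d^n$. Summing the coordinates shows that $|\delta|n/d$ is an integer, so it is at least $q(a)$.

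In (3), represent the weights by $0/1$-vectors in $\Z^{3n}$ with one entry $1$ in each block of size $n$. Now $\sum_wna_ww=(1,\dots,1)$, and the same argument applies with $|\delta|\le3^{3n/2}$.
\end{proof}

\section{The circle action on the Kempf--Ness set}\label{sec:circle}
In Sections~\ref{sec:circle}--\ref{sec:upper} we work in the setting of Theorem~\ref{thm:main}. The group and the representation are defined over $\Q$, and $\sigma$ and $\beta$ are unchanged by extension of algebraically closed fields. So we take $K=\C$. We also replace $V$ by $V\oplus\C^2$, with trivial action on $\C^2$. This does not decrease $\sigma(G,V)$, and afterwards $\sigma(T,V)=r$. In these three sections, $N$ denotes the new dimension.

Let $R=\C[V]^G$ and $X=\operatorname{Proj}R$. Then $X$ is a normal projective variety of dimension less than $N$. Fix a multiple $Q$ of $(2r)!$ such that $\bigoplus_kR_{kQ}$ is generated by $R_Q$. Then $\OO_X(Q)$ is an ample line bundle, and we put $L=\frac1Qc_1(\OO_X(Q))$. None of our estimates will depend on $Q$. Subvarieties are irreducible, and they are closed unless we say otherwise.

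Choose a maximal compact subgroup $U\subseteq G$ such that $T\cap U$ is a maximal torus of $U$, and choose a $U$-invariant Hermitian inner product on $V$. Define
$$
\MM=\{v\in V\mid \|v\|=1,\ \langle\xi v,v\rangle=0\text{ for all }\xi\in\operatorname{Lie}G\},\qquad M=\MM/U.
$$
We give $M$ the metric $\rho(Uu,Uv)=\min_{g\in U}\|u-gv\|$. The circle $\TT=\R/\Z$ acts isometrically on $M$ by $\theta\cdot v=e^{2\pi i\theta}v$. We use the following form of the Kempf--Ness theorem \cite{KN79,Kir84}. Two points of $\MM$ on which all invariants agree lie in the same $U$-orbit, and the natural map $\psi:M\to X$ induces a homeomorphism $M/\TT\cong X$ for the classical topology. We write $\rho$ also for the quotient metric on $X$.

Elements of $R_Q$ restrict to functions on $M$. Accordingly, a continuous section of $\OO_X(Q)$ over $W\subseteq X$ is the same as a continuous function $s$ on $\psi^{-1}(W)$ with $s(\theta\cdot m)=e^{2\pi iQ\theta}s(m)$.

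The goal of this section is the following statement. Put
$$
\eps=\frac1{40r^2}.
$$

\begin{proposition}\label{prop:width}
Let $Z\subseteq X$ be a subvariety of dimension $d\ge1$. Suppose that $Z$ is covered by finitely many relatively open sets $W_j$, each contained in an open ball of radius $\eps$ in $X$. Then some $2d+1$ of the $W_j$ have a common point.
\end{proposition}

\subsection{Approximate symmetries}
For $x\in X$ and $\theta\in\TT$, let $\ell_x(\theta)=\rho(m,\theta\cdot m)$, where $m$ is any point of $\psi^{-1}(x)$. Write $|\theta|$ for the distance from $\theta$ to $0$ in $\TT$. The triangle inequality gives
\begin{equation}\label{eq:length}
\ell_x(\theta+\theta')\le\ell_x(\theta)+\ell_x(\theta'),\qquad
\ell_x(\theta)\le2\pi|\theta|,\qquad
\ell_y(\theta)\le\ell_x(\theta)+2\rho(x,y).
\end{equation}
Let $\FF\subseteq\TT$ be the set of elements of order at most $r$. The next lemma is the only place where the torus enters.

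\begin{lemma}\label{lem:farey}
If $\ell_x(\theta)\le\delta$, then there is $\phi\in\FF$ with $|\theta-\phi|\le\delta/4$ and $\ell_x(\phi)\le3\delta$.
\end{lemma}

\begin{proof}
There are $v\in\MM$ above $x$ and $g\in U$ with $\|gv-e^{2\pi i\theta}v\|\le\delta$. Since $U$ is connected, we may conjugate $g$, move $v$ accordingly, and assume $g\in T\cap U$. Let $v=\sum_wv_w$ be the weight decomposition, which is orthogonal, and put $a_w=\|v_w\|^2$. Taking $\xi\in\operatorname{Lie}T$ in the definition of $\MM$ shows that $a\in\Pi$.

Write $w(g)=e^{2\pi i(\theta+\theta_w)}$ with $\theta_w\in[-\frac12,\frac12]$. Then
$$
\delta^2\ge\sum_wa_w|e^{2\pi i\theta_w}-1|^2\ge16\sum_wa_w\theta_w^2\ge16\Big(\sum_wa_w|\theta_w|\Big)^2.
$$
Since $a$ is a convex combination of vertices, some vertex $b$ of $\Pi$ satisfies $\sum_wb_w|\theta_w|\le\delta/4$. Put $q=q(b)$, so that $q\le r$ by Lemma~\ref{lem:vertices}. The relation $\sum_wqb_ww=0$ has integer coefficients, and therefore $\prod_ww(g)^{qb_w}=1$. This says that $\phi=\theta+\sum_wb_w\theta_w$ satisfies $q\phi=0$ in $\TT$. Finally, $\ell_x(\phi)\le\delta+2\pi\delta/4\le3\delta$ by \eqref{eq:length}.
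\end{proof}

Let $\Gamma_x(\delta)$ be the finite subgroup of $\TT$ generated by all $\phi\in\FF$ with $\ell_x(\phi)\le\delta$. Its order is a least common multiple, but for small $\delta$ it stays small.

\begin{lemma}\label{lem:group}
If $\delta<1/(3r^2)$, then $|\Gamma_x(\delta)|<2r$.
\end{lemma}

\begin{proof}
Suppose not. Among the generators, choose a minimal subset that generates a group $\Gamma'$ of order at least $2r$. Omit one element $\phi$ of this subset. The others generate a group $\Gamma$ of order less than $2r$, so each element of $\Gamma$ is a sum of fewer than $2r$ of them. As $\phi$ has order at most $r$, each element of $\Gamma'$ is a sum of fewer than $3r$ generators. Hence $\ell_x\le3r\delta<1/r$ on $\Gamma'$.

On the other hand, $\Gamma'$ meets the interval $[\frac1{4r},\frac3{4r}]$, because $|\Gamma'|\ge2r$. Every point of this interval is at distance at least $\frac1{4r}$ from $\FF$. This contradicts Lemma~\ref{lem:farey}.
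\end{proof}

\subsection{Local trivializations}
We now trivialize $\OO_X(Q)$ on the sets $W_j$ in such a way that the transition functions have logarithms.

\begin{proof}[Proof of Proposition~\ref{prop:width}]
Let $W_j$ lie in the ball of radius $\eps$ around $x_j$, and choose $m_j\in\psi^{-1}(x_j)$. Since $12\eps<1/(3r^2)$, Lemma~\ref{lem:group} applies to all groups $\Gamma_x(\delta)$ with $\delta\le12\eps$. For each of them, the circle $\TT/\Gamma_x(\delta)$ has length greater than $\frac1{2r}\ge20\eps$.

Put $\Gamma_j=\Gamma_{x_j}(6\eps)$ and $q_j=|\Gamma_j|$. For $m\in\psi^{-1}(W_j)$, the open set
$$
\Theta_j(m)=\{\theta\in\TT\mid\rho(m,\theta\cdot m_j)<\eps\}
$$
is non-empty. If $\theta,\theta'\in\Theta_j(m)$, then $\ell_{x_j}(\theta-\theta')<2\eps$. By Lemma~\ref{lem:farey}, $\theta-\theta'$ is within $\eps/2$ of $\Gamma_j$. So the image of $\Theta_j(m)$ in $\TT/\Gamma_j$ lies in an arc of length $\eps/2$. It follows that
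$$
\int_\TT\max\{0,\eps-\rho(m,\theta\cdot m_j)\}\,e^{2\pi iq_j\theta}\,d\theta
$$
is a positive multiple of $e^{2\pi iq_j\tau_j(m)}$ for a unique $\tau_j(m)\in\TT/\Gamma_j$, and that $\tau_j(m)$ lies in the same arc. The function $\tau_j$ is continuous, and $\tau_j(\theta\cdot m)=\tau_j(m)+\theta$. As $q_j$ divides $Q$, the function $s_j=e^{2\pi iQ\tau_j}$ is a nowhere vanishing continuous section of $\OO_X(Q)$ over $W_j$.

Suppose that $W_j\cap W_k\ne\emptyset$. Then $\rho(m_j,\theta_0\cdot m_k)<2\eps$ for some $\theta_0\in\TT$. By \eqref{eq:length}, both $\Gamma_j$ and $\Gamma_k$ are contained in $\Gamma=\Gamma_{x_j}(12\eps)$. Thus $\tau_j-\tau_k$ defines a continuous map $W_j\cap W_k\to\TT/\Gamma$. Take $m$ above a point of $W_j\cap W_k$, and take $\theta\in\Theta_j(m)$ and $\theta'\in\Theta_k(m)$. Then $\rho(\theta\cdot m_j,\theta'\cdot m_k)<2\eps$, and so
$$
\ell_{x_j}(\theta-\theta'+\theta_0)<4\eps.
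$$
By Lemma~\ref{lem:farey}, $\theta-\theta'+\theta_0$ is within $\eps$ of $\Gamma$. Hence $\tau_j-\tau_k$ takes all its values within $2\eps$ of the fixed point $-\theta_0$ of the circle $\TT/\Gamma$. It therefore lifts to a continuous function $t_{jk}:W_j\cap W_k\to\R$. As $|\Gamma|$ divides $Q$, we have $s_j/s_k=e^{2\pi iQt_{jk}}$.

Consequently $c_1(\OO_X(Q))|_Z$ is represented, up to sign, by the \v Cech cocycle $Q(t_{jk}+t_{kl}-t_{jl})$ of the cover $\{W_j\}$, with values in the constant sheaf $\Z$. Its $d$-th cup power comes from the \v Cech cohomology of the same cover in degree $2d$. If no $2d+1$ of the $W_j$ meet, then this group is zero, and so $(L^d\cdot Z)=0$. That is impossible, because $L$ is ample.
\end{proof}

\section{Degrees of subvarieties of the quotient}\label{sec:degrees}
The intersection numbers $(L^d\cdot Z)$ are positive rational numbers, whose denominators may be very large. We bound them from below by a geometric argument. Put
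$$
\lambda=\frac{\eps}{15N\log(16r)}=\frac1{600Nr^2\log(16r)}.
$$

\begin{proposition}\label{prop:degree}
Every subvariety $Z\subseteq X$ of dimension $d\ge1$ satisfies $(L^d\cdot Z)\ge\frac12(\lambda/4)^{2d}$.
\end{proposition}

We will show that a subvariety of smaller degree has a cover forbidden by Proposition~\ref{prop:width}. The principle that small volume gives a fine cover of small multiplicity is due to Gromov and Guth, see \cite{Gro83,Gut17,Nab22}. In our situation it has a short proof, based on the clustering by exponential shifts of Miller, Peng, Vladu and Xu \cite[Lemma~2.2]{MPVX15}.

\subsection{Degree and volume}
We recall the structure of the singular K\"ahler quotient $X$, see \cite{Lun73} and \cite[Section~2]{Sja95}. According to stabilizer type, $X$ is a disjoint union of finitely many smooth locally closed subvarieties $S$ with the following properties. The preimage $\MM_S\subseteq\MM$ of $S$ is a manifold, and $\MM_S\to S$ is a smooth fiber bundle whose fibers are the $(U\times\TT)$-orbits. At each $v\in\MM_S$, the orthogonal complement of the orbit in $T_v\MM_S$ is a complex subspace of $V$, called the horizontal space. It maps $\C$-linearly and bijectively onto the tangent space of $S$. This gives $S$ a K\"ahler metric, whose K\"ahler form $\omega_S$ pulls back to the restriction of the standard form $\omega_0$ of $V$.

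\begin{lemma}\label{lem:content}
Let $Z\subseteq X$ be a subvariety of dimension $d\ge1$, and let $c>(L^d\cdot Z)$. Then $Z$ is a countable union of sets $B_i$ with $\sum_i(\frac12\diam B_i)^{2d}<c$, where diameters are taken with respect to $\rho$.
\end{lemma}

\begin{proof}
Define a continuous Hermitian metric $h$ on $\OO_X(Q)$ by $|s|_h(\psi(m))=|s(m)|$. On a stratum $S$, its curvature form is $\frac Q\pi\omega_S$. To check this, let $\alpha=\operatorname{Im}\langle dv,v\rangle$, so that $d\alpha=2\omega_0$. Let $f\in R_Q$, and write $d^cu=-du\circ J$. Where $f\ne0$, the pullback of $d^c\log|f|_h$ to $\MM_S$ equals $d\arg f-Q\alpha$. Indeed, both forms vanish along the orbits, and they agree on horizontal vectors by the Cauchy--Riemann equations. Hence $-\frac1{2\pi}dd^c\log|f|_h=\frac Q\pi\omega_S$.

Let $Z^\circ$ be a smooth, dense, Zariski open subset of $Z$ that lies in a single stratum $S$. Pull $h$ back to a resolution of $Z$ that is an isomorphism over $Z^\circ$. Its local weights are continuous, and they are plurisubharmonic outside a proper analytic subset. So they are plurisubharmonic everywhere. The Bedford--Taylor measure $c_1(h)^d$ is then positive, with total mass $Q^d(L^d\cdot Z)$, see \cite{BT82}. Restricting it to $Z^\circ$ gives
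$$
\operatorname{vol}(Z^\circ)=\frac1{d!}\int_{Z^\circ}\omega_S^d\le\frac{\pi^d}{d!}(L^d\cdot Z).
$$

A path in a stratum lifts to a path of the same length in $\MM$. So on any submanifold of a stratum, $\rho$ is at most the Riemannian distance. The complement $Z\setminus Z^\circ$ is a finite union of such submanifolds of real dimension less than $2d$, and hence has $2d$-dimensional Hausdorff measure zero. The Hausdorff measure of $Z^\circ$ is at most $\operatorname{vol}(Z^\circ)$. Since $\pi^d/d!$ is the volume of the unit ball in $\R^{2d}$, the lemma follows from the definition of Hausdorff measure.
\end{proof}

\subsection{Random covers}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Suppose that $(L^d\cdot Z)<\frac12(\lambda/4)^{2d}$. By Lemma~\ref{lem:content}, $Z$ is a union of non-empty sets $B_i$, of diameters $\delta_i$, with
\begin{equation}\label{eq:small}
\sum_i(2\delta_i/\lambda)^{2d}<\tfrac12.
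\end{equation}
Let $x_1,\dots,x_t$ be a maximal subset of $X$ whose points are at mutual distance at least $\eps/3$. Lifting them to unit vectors of $V\cong\R^{2N}$ and comparing volumes of balls gives $t\le(1+6/\eps)^{2N}\le(16r)^{4N}$.

Let $\xi_1,\dots,\xi_t$ be independent exponential random variables with mean $\lambda$. Define
$$
f_j(z)=\xi_j-\rho(z,x_j),\qquad C_j=\{z\in Z\mid f_j(z)=\max_kf_k(z)\}.
$$
The compact sets $C_j$ cover $Z$. The probability that some $\xi_j$ exceeds $\eps/3$ is at most $t(16r)^{-5N}\le\frac12$. If none does, then $C_j$ lies within distance $2\eps/3$ of $x_j$, because $\max_kf_k\ge-\eps/3$ everywhere.

Fix $z\in Z$ and $\eta\geq 0$. We claim that the probability that $2d+1$ of the numbers $f_j(z)$ are within $\eta$ of the largest is at most $(\eta/\lambda)^{2d}$. We may assume $t>2d$. Almost surely the numbers are distinct. Condition on the set $I$ of indices of the $2d$ largest, and on all $\xi_k$ with $k\notin I$. Let $u=\max_{k\notin I}f_k(z)$. The variables $\xi_j$, $j\in I$, are then independent, and each is conditioned only on $f_j(z)>u$. By memorylessness, each satisfies $f_j(z)\le u+\eta$ with probability at most $1-e^{-\eta/\lambda}\le\eta/\lambda$. This proves the claim.

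Choose a point $z_i$ in each $B_i$. The $f_j$ are $1$-Lipschitz. So if a point of $B_i$ lies in $2d+1$ of the $C_j$, then $2d+1$ of the numbers $f_j(z_i)$ are within $2\delta_i$ of the largest. By the claim and \eqref{eq:small}, the probability that this happens for some $i$ is less than $\frac12$.

Hence there is an outcome in which each $C_j$ lies within $2\eps/3$ of $x_j$, and no $2d+1$ of the $C_j$ meet. By compactness, sufficiently small open neighborhoods of the $C_j$ in $Z$ lie in balls of radius $\eps$, and no $2d+1$ of them meet. This contradicts Proposition~\ref{prop:width}.
\end{proof}

\section{Degree upper bounds via base point freeness}\label{sec:upper}
We need two results from birational geometry, for whose terminology we refer to \cite{Kol97}. The first is due to Braun, Greb, Langlois and Moraga. A normal projective variety $Y$ is of \emph{Fano type} if there is an effective $\Q$-divisor $\Delta$ such that $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is ample.

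\begin{theorem}[{\cite[Corollary~3]{BGLM24}}]\label{thm:fano}
Let a reductive group act on a complex projective variety of Fano type. Then the GIT quotient with respect to any linearized ample line bundle is of Fano type.
\end{theorem}

The second is Koll\'ar's form of the theorem of Angehrn and Siu \cite{AS95}.

\begin{theorem}[{\cite[Theorem~6.4]{Kol97}}]\label{thm:AS}
Let $(Y,\Delta)$ be a complex projective klt pair, let $H$ be an ample $\Q$-Cartier $\Q$-divisor, and let $x\in Y$ be a closed point. Suppose that $c(1),\dots,c(\dim Y)$ are positive numbers with $\sum_dd/c(d)\le1$, and that $(H^d\cdot Z)>c(d)^d$ for every subvariety $Z\ni x$ of dimension $d\ge1$. Then there is an effective $\Q$-Cartier $\Q$-divisor $B\equiv H$ such that $(Y,\Delta+B)$ is not klt at $x$, but is klt in a punctured neighborhood of $x$.
\end{theorem}

We first describe invariants as sections of a Weil divisor. Let $y_0,y_1\in R_1$ be the coordinates on the summand $\C^2$ that we added to $V$. Then $R$ is a polynomial ring in $y_0,y_1$ over the original invariant ring. Let $D$ be the prime divisor $\{y_0=0\}$ on $X$. The locus $y_0=y_1=0$ has codimension at least $2$, and on its complement $\OO_X(kD)$ is the line bundle $\OO_X(k)$. Since $R_{y_0}\cap R_{y_1}=R$, we get
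$$
H^0(X,\OO_X(kD))=\{F/y_0^k\mid F\in R_k\}.
$$
The divisor $D$ is $\Q$-Cartier and ample, with class $L$.

\begin{lemma}\label{lem:index}
For every $x\in X$ there is $1\leq q\le r$ with the following property. If $q$ divides $k$, then $kD$ is Cartier near $x$, and the section $F/y_0^k$ generates $\OO_X(kD)$ at $x$ exactly when $F$ does not vanish at $x$.
\end{lemma}

\begin{proof}
Take $v\in\MM$ above $x$. Let $q$ be the greatest common divisor of the degrees of the homogeneous invariants that are non-zero at $v$. All invariants agree on $v$ and $e^{2\pi i/q}v$, so $\ell_x(1/q)=0$ by the Kempf--Ness theorem. Lemma~\ref{lem:farey} gives $q\le r$. If $q\mid k$, then there are homogeneous invariants $f,f'$, non-zero at $v$, with $\deg f-\deg f'=k$. The rational function $f/(f'y_0^k)$ has divisor $-kD$ near $x$, so it generates $\OO_X(kD)$ there. The quotient of $F/y_0^k$ by this generator is $Ff'/f$.
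\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $x\in X$, and let $q$ be as in Lemma~\ref{lem:index}. Let $k$ be the least multiple of $q$ with $k\ge20N^2/\lambda^2$. Then
$$
k\le20N^2/\lambda^2+r\le10^7N^4r^4\log^2(16r).
$$
We will find an invariant of degree $k$ that does not vanish at $x$.

Theorem~\ref{thm:fano}, applied to $\mathbb P(V)$, gives a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. Put $c=k\lambda^2/40$. Then $c\ge N^2/2\ge\sum_{d=1}^{\dim X}d$. By Proposition~\ref{prop:degree}, every subvariety $Z$ of dimension $d\ge1$ satisfies
$$
((kD)^d\cdot Z)\ge\tfrac12(k\lambda^2/16)^d>c^d.
$$
So Theorem~\ref{thm:AS} gives an effective $B\equiv kD$ such that $x$ is an isolated point of the non-klt locus of $(X,\Delta+B)$.

The divisor $kD$ need not be Cartier away from $x$, so we spell out the vanishing argument. The $\Q$-Cartier divisor $A=kD-(K_X+\Delta+B)$ is numerically equivalent to $-(K_X+\Delta)$, and hence is ample. Let $\mu:X'\to X$ be a log resolution of $(X,\Delta+B)$ on which $\mu^*A$ has simple normal crossing support, and put
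$$
\mathcal G=\mu_*\OO_{X'}(K_{X'}+\lceil\mu^*A\rceil).
$$
By Kawamata--Viehweg vanishing on $X'$ and the Leray spectral sequence, $H^1(X,\mathcal G)=0$. The pushforward of the divisor $K_{X'}+\lceil\mu^*A\rceil$ is $kD-\lfloor\Delta+B\rfloor$, so $\mathcal G\subseteq\OO_X(kD)$. Near $x$ the divisor $kD$ is Cartier, and there
$$
\mathcal G=\mathcal J(X,\Delta+B)\otimes\OO_X(kD),
$$
where $\mathcal J$ is the multiplier ideal. Therefore $x$ is an isolated point of the support of $\OO_X(kD)/\mathcal G$. This quotient has a global section that is the class of a local generator at $x$ and is zero elsewhere. Since $H^1(X,\mathcal G)=0$, the section lifts to $H^0(X,\OO_X(kD))$. The lift generates $\OO_X(kD)$ at $x$, because $\mathcal J_x$ is a proper ideal. By Lemma~\ref{lem:index}, some $F\in R_k$ does not vanish at $x$.

Every semistable vector lies above some point of $X$. This proves the bound on $\sigma(G,V)$, as $N$ here is the original dimension plus $2$. The bound on $\beta(G,V)$ follows from \eqref{eq:derksen}.
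\end{proof}

\section{Degree lower bounds for a single form or tensor}\label{sec:lower}
We return to an arbitrary algebraically closed field $K$. The lower bounds in this section combine two known ideas. Symmetries of a point restrict the degrees of the invariants that are non-zero there. This is the degree period of B\"urgisser and Ikenmeyer \cite{BI17}. Symmetries also restrict Kempf's optimal parabolic subgroup, which is how Derksen and Makam \cite{DM21} verify stability properties in positive characteristic. Supports in which the weights double at each step, like the ones below, also occur in the work of Franks and Reichenbach on weight margins \cite{FR21}.

\subsection{Symmetries and semistability}
For a one-parameter subgroup $\gamma$ of $\SL(V)$, the parabolic subgroup $P(\gamma)$ is the stabilizer of the flag obtained by adding up the weight spaces of $\gamma$ in decreasing order of weight. The same holds factor by factor for products of special linear groups.

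\begin{theorem}[{Kempf \cite[Section~3]{Kem78}}]\label{thm:kempf}
Let $v\ne0$ be an unstable vector in a representation of a connected reductive group $G$. There is a parabolic subgroup $P$, normalized by every $g\in G$ with $gv\in Kv$, such that each maximal torus of $P$ contains a one-parameter subgroup $\gamma$ with $P(\gamma)=P$ and $\lim_{t\to0}\gamma(t)v=0$.
\end{theorem}

In our examples, scalar matrices act by scalars. So an element of the corresponding product of general linear groups that fixes $v$ can be rescaled to an element of $G$ that fixes $Kv$. It therefore preserves the flags that define $P$.

We will also use a standard formula. If $F\ne0$ is a homogeneous $\SL_n$-invariant of degree $D$ on $S^d(K^n)^{\oplus m}$, then $dD/n$ is an integer and
\begin{equation}\label{eq:character}
F(gv)=\det(g)^{dD/n}F(v)\qquad(g\in\GL_n).
\end{equation}
For tensors, $D/n$ is an integer and $F((g,g,g)v)=\det(g)^{3D/n}F(v)$.

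\begin{lemma}\label{lem:period}
Let $f\in S^d(K^n)$, and suppose that $(1,\dots,1)$ is a non-negative combination of the exponent vectors of the monomials in $f$. Suppose that $f$ is fixed by a diagonal matrix $g$ with distinct eigenvalues, and that $\det(g)$ has finite order $e$. Then $\sigma(\SL_n,S^d(K^n))\ge ne/d$. If $d=3$, then also $\sigma(\SL_n^3,(K^n)^{\otimes3})\ge ne/3$.
\end{lemma}

\begin{proof}
By the first assumption, $f$ is semistable for the diagonal torus. Suppose that $f$ is unstable for $\SL_n$. The flag in Theorem~\ref{thm:kempf} is $g$-stable, so it consists of coordinate subspaces. Then $P$ contains the diagonal torus, and this torus makes $f$ unstable, a contradiction. So $f$ is semistable. If $F$ is a homogeneous invariant of degree $D>0$ with $F(f)\ne0$, then $e$ divides $dD/n$ by \eqref{eq:character}.

For $d=3$, let $v$ be the sum of $x_i\otimes x_j\otimes x_k$ over all ordered triples such that $x_ix_jx_k$ occurs in $f$. This tensor is fixed by $(g,g,g)$. Take the given combination of exponent vectors, and distribute each coefficient evenly over the orderings of its monomial. We get a non-negative function on the support of $v$ whose three marginals are all $(\frac13,\dots,\frac13)$. So $v$ is semistable for the diagonal torus of $\SL_n^3$, and the same argument applies.
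\end{proof}

\subsection{Cubic forms and tensor actions}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose first that $d\geq 3$ and $d-1\ne0$ in $K$. Take
$$
f=\sum_{i=1}^{n-1}x_i^{d-1}x_{i+1}+x_n^d.
$$
Give the monomials, in this order, the coefficients $c_1=1/(d-1)$, then $c_i=(1-c_{i-1})/(d-1)$ for $1<i<n$, and $c_n=(1-c_{n-1})/d$. These are positive, and the resulting combination of exponent vectors is $(1,\dots,1)$.

Let $\zeta$ be a root of unity of order $(d-1)^{n-1}$. Let $g=\diag(\zeta^{a_1},\dots,\zeta^{a_n})$ with $a_i=(1-d)^{i-1}$. Then $g$ fixes $f$. Its eigenvalues have the distinct orders $(d-1)^{n-i}$. Since $\sum_ia_i\equiv1\pmod{d-1}$, the order of $\det(g)$ is $(d-1)^{n-1}$. Lemma~\ref{lem:period} now gives the last statement of the theorem. For $d=3$, it also gives the first two statements when $\kar(K)\ne2$.

Now let $\kar(K)=2$ and $n\ge8$. Take
$$
f=\sum_{i=1}^{n-1}x_i^2x_{i+1}+x_1x_4x_n.
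$$
Give the last monomial a coefficient $u\in[0,\frac57]$, and give $x_i^2x_{i+1}$ the coefficient $c_i$, where
$$
c_1=\frac{1-u}2,\quad c_2=\frac{1+u}4,\quad c_3=\frac{3-u}8,\quad c_4=\frac{5-7u}{16},\quad c_i=\frac{1-c_{i-1}}2\ \ (5\le i<n).
$$
All $c_i$ lie in $[0,\frac12]$, and the combination of exponent vectors is $(1,\dots,1,c_{n-1}+u)$. For $u=0$ the last entry is less than $1$. For $u=\frac57$ we have $c_7=\frac38$, and $c_i\in[\frac5{16},\frac38]$ for all $i\ge7$, so the last entry exceeds $1$. Hence some value of $u$ gives $(1,\dots,1)$.

Let $b=|(-2)^{n-1}-7|$. This is odd, so $K$ contains a root of unity $\zeta$ of order $b$. Let $g=\diag(\zeta^{a_1},\dots,\zeta^{a_n})$ with $a_i=(-2)^{i-1}$. Then $g$ fixes $f$, because $a_1+a_4+a_n=\pm b$. For $1\le k\le n-2$ we have $0<|(-2)^k-1|<b$, and $(-2)^{n-1}-1\equiv6\pmod b$. So the eigenvalues of $g$ are distinct. Finally, $3\sum_ia_i=1-(-2)^n\equiv15\pmod b$, so $\det(g)$ has order at least $b/15$. Lemma~\ref{lem:period} gives the lower bound $n(2^{n-1}-7)/45$ for both actions, and this is at least $n2^n/100$.
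\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:growth} and~\ref{thm:sample}]
In characteristic zero, Weyl's polarization theorem \cite{Wey39} gives $\beta(G,V^{\oplus m})\le\beta(G,V^{\oplus\dim V})$ for every $m$. So for the upper bounds we may assume that $m$ is at most the dimension of one copy. Apply Theorem~\ref{thm:main} and Lemma~\ref{lem:torus-bounds}. For cubic forms, $N\le n^6$ and $r\le n3^{n-1}$. For tensors, $N\le n^6$ and $r\le n3^{3n/2}$. For forms of degree $d$, we have $N\le(d+1)^{2n}$ and $r\le nd^{n-1}$. This gives the stated upper bounds. The lower bounds are in Theorem~\ref{thm:lower}, where $\frac nd(d-1)^{n-1}\ge(d-1)^{n-2}$ for $n,d\ge3$.
\end{proof}

\section{Degree lower bounds in positive characteristic}\label{sec:charp}
Let $\kar(K)=p>0$, and let $V$ have basis $x_i,y_i,z_i$ for $1\le i\le n$. Consider
$$
h=\sum_{i=1}^n(y_i^pz_i+z_i^py_i),\qquad
w=\Big(h,\ \sum_{i=1}^nx_i^pz_i\Big)\in S^{p+1}(V)^{\oplus2}.
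$$
The form $h$ is Hermitian, and its stabilizer contains a unipotent group of order $p^{n^2}$. We will make this group act faithfully by translations on a line. A non-constant polynomial that is invariant under these translations must have large degree. For finite groups, this kind of obstruction was studied by Elmer and Kohls \cite{EK14}.

\subsection{Semistability}

\begin{proposition}\label{prop:semistable}
The point $w$ is $\SL(V)$-semistable.
\end{proposition}

\begin{proof}
Write $V=V_0\otimes K^n$, where $V_0$ has basis $x,y,z$, and $x_i=x\otimes e_i$, $y_i=y\otimes e_i$, $z_i=z\otimes e_i$. Let $H\subseteq\GL_n$ be the group of monomial matrices whose non-zero entries are $(p+1)$-th roots of unity. Then $H$ fixes $w$. The $H$-module $K^n$ is irreducible, because the diagonal subgroup acts by distinct characters that are permuted transitively. So the $H$-stable subspaces of $V$ are the spaces $V_0'\otimes K^n$ with $V_0'\subseteq V_0$.

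Suppose that $w$ is unstable. The flag in Theorem~\ref{thm:kempf} then comes from a flag in $V_0$. Choose a basis of $V_0$ adapted to it. Its tensor product with $e_1,\dots,e_n$ defines a maximal torus of $P$. Let $\gamma$ be the one-parameter subgroup in this torus given by the theorem. Since $P(\gamma)=P$, its weight on a basis vector depends only on the step of the flag at which that vector appears. So $\gamma=\gamma_0\otimes1$ for a one-parameter subgroup $\gamma_0$ of $\SL(V_0)$. Setting the variables with $i>1$ to zero, we see that $\gamma_0$ drives both
$$
f_1=y^pz+z^py\qquad\text{and}\qquad f_2=x^pz
$$
to zero.

Let $\nu(f)$ be the order of vanishing of $\gamma_0(t)f$ at $t=0$. Then $\nu$ is additive on products, and $\nu(f_1),\nu(f_2)>0$. Since $\det\gamma_0=1$, the sum of $\nu$ over any basis of $V_0$ is at most $0$. We have $f_1=zl_1\cdots l_p$, where $z,l_1,\dots,l_p$ are pairwise independent linear forms in $y,z$. Adding the inequalities for the bases $x,z,l_a$ gives
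$$
0<\nu(f_1)+\nu(f_2)=p\nu(x)+2\nu(z)+\sum_a\nu(l_a)\le(2-p)\nu(z).
$$
So $\nu(z)<0$, and then $\nu(f_2)>0$ forces $\nu(x)>0$. The bases $x,l_a,l_b$ now give $\nu(l_a)+\nu(l_b)<0$ for all $a\ne b$. Hence $\sum_a\nu(l_a)<0$ and $\nu(f_1)<0$, a contradiction.
\end{proof}

\subsection{Translations on a line}
Let $E$ be the span of the $y_i$ and $z_i$. For an $n\times n$ matrix $A$, define $u_A\in\SL(V)$ by $y_i\mapsto y_i+\sum_jA_{ij}z_j$, with all $x_i$ and $z_i$ fixed. Then
$$
u_Ah=h+\sum_{i,j}(A_{ij}+A_{ji}^p)z_i^pz_j.
$$
Let $\mathcal A$ be the additive group of matrices with $A_{ij}+A_{ji}^p=0$ for all $i,j$. There are $p$ choices for each diagonal entry and $p^2$ choices for each pair $(A_{ij},A_{ji})$ with $i<j$. So $|\mathcal A|=p^{n^2}$.

\begin{proof}[Proof of Theorem~\ref{thm:charp}]
By Proposition~\ref{prop:semistable}, it suffices to show that a homogeneous invariant $F$ of degree $D>0$ with $F(w)\ne0$ has $D\ge2np^{n^2}$. Define a polynomial function on $E^n$ by
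$$
\Phi(l_1,\dots,l_n)=F\Big(h,\ \sum_ix_i^pl_i\Big).
$$
Then $\Phi(z_1,\dots,z_n)\ne0$. Also $\Phi(u_Al_1,\dots,u_Al_n)=\Phi(l_1,\dots,l_n)$ for all $A\in\mathcal A$.

Put $e=(p+1)D/(3n)$. For $C\in\GL_n$, the substitution $x_i\mapsto\sum_jC_{ij}x_j$ fixes $h$ and replaces $l_j$ by $\sum_iC_{ij}^pl_i$. By \eqref{eq:character}, it multiplies $\Phi$ by $\det(C)^e$. Every invertible matrix has the form $(C_{ij}^p)$, so we draw three conclusions:
\begin{itemize}
\item $\Phi$ is homogeneous of degree $e/p$ in each argument;
\item $\Phi$ is unchanged when a multiple of one argument is added to another;
\item $\Phi$ is non-zero on every basis of the span of $z_1,\dots,z_n$.
\end{itemize}

Since $\mathcal A$ is finite and $K$ is infinite, there are $a,b\in K^n$ such that the additive map $\chi(A)=\sum_{i,j}a_iA_{ij}b_j$ is injective on $\mathcal A$. Consider the linear functional $z_j\mapsto b_j$ on the span of the $z_j$. Let $l_1,\dots,l_{n-1}$ be a basis of its kernel, and let $l_n$ be a vector on which it takes the value $1$. Put $y=\sum_ia_iy_i$ and
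$$
\varphi(t)=\Phi(l_1,\dots,l_{n-1},y+tl_n).
$$
The polynomial $\varphi$ has degree exactly $e/p\ge1$, with leading coefficient $\Phi(l_1,\dots,l_n)$.

For $A\in\mathcal A$, the map $u_A$ fixes every $l_i$, and $u_Ay\equiv y+\chi(A)l_n$ modulo $l_1,\dots,l_{n-1}$. Hence $\varphi(\chi(A))=\varphi(0)$. So $\varphi(t)-\varphi(0)$ has at least $p^{n^2}$ roots, and $e/p\ge p^{n^2}$. We conclude that
$$
D=\frac{3ne}{p+1}\ge\frac{3p}{p+1}\,n\,p^{n^2}\ge2n\,p^{n^2}.\qedhere
$$
\end{proof}

\begin{remark}
Let $p=2$. The one-parameter subgroup with weights $-1,-1,2$ on $x_i,y_i,z_i$ degenerates $w$ to $(\sum_iy_i^2z_i,\sum_ix_i^2z_i)$. Up to the order of the two forms, this is the polystable point of \cite[Proposition~6.2]{DM21}. So in characteristic $2$, the case excluded from the lower bound for cubic forms in \cite{DM21}, every homogeneous invariant of positive degree less than $2n\,2^{n^2}$ vanishes at that point.
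\end{remark}

\end{document}
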